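\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\M{\mathfrak M}
\newcommand\z{\mathfrak z}
\newcommand\cC{\mathcal C}
\newcommand\cY{\mathcal Y}
\newcommand\cO{\mathcal O}
\newcommand\cV{\mathcal V}
\newcommand\n{\mathbf n}
\newcommand\id{\mathrm{id}}
\newcommand\git{/\!\!/}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\Aut{Aut}

\begin{document}

\title[Moduli spaces as local hyperk\"ahler quotients]{Ricci-flat metrics on moduli spaces of sheaves on K3 surfaces are locally finite-dimensional hyperk\"ahler quotients}
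\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near a singular point, a moduli space of sheaves on a K3 surface and its symplectic resolutions are biholomorphic to Nakajima quiver varieties. We extend this description to the Ricci-flat metrics. Over a fixed neighbourhood of the singular point, Yau's metric on each nearby resolution is equal to the hyperk\"ahler quotient of a real-analytic hyperk\"ahler metric on a ball in the representation space of the quiver. The level of the moment map is given by the stability condition. The metrics on the ball satisfy analytic bounds which are uniform up to the wall.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Smooth moduli spaces of sheaves on a K3 surface and smooth Nakajima quiver varieties are hyperk\"ahler for different reasons. The metric on a quiver variety is the hyperk\"ahler quotient of a flat vector space \cite{HKLR,Na}. The metric on a moduli space comes from Yau's theorem, which gives no formula for it.

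Arbarello and Sacc\`a \cite{AS1} showed that the two kinds of spaces agree locally as complex varieties. For sheaves of pure dimension one and a non-generic polarization, they identified the germ of the moduli space with that of a quiver variety, and the resolutions given by nearby polarizations with variations of GIT. The formality statement behind this result was later proved in general \cite{BZ,BMM}. The local description and its wall-crossing are now known for Bridgeland moduli spaces \cite{AS2}; see also \cite{To,HL,Da}. All these results are holomorphic. Our aim is to prove the corresponding statement for the hyperk\"ahler structures.

The two metrics are never locally isometric (Remark \ref{flat}). We show that it is enough to replace the flat metric on the representation space by a curved one. The quiver, the group, the complex moment map and the character stay the same.

We need some notation. Let $S$ be a complex projective K3 surface and $v$ a primitive Mukai vector with $v^2\ge0$. A stability condition $\sigma$ determines a class on $M_\sigma(v)$, which we normalize to have fixed volume. Let $\omega_\sigma$ be the Ricci-flat K\"ahler form in this class. Fix a rational stability condition $\sigma_0$ for which the wall-crossing morphisms $h:M_\sigma(v)\to M_{\sigma_0}(v)$ are resolutions. Let $F$ be a $\sigma_0$-polystable object, with Ext-quiver $Q$ and dimension vector $\n$. The space $V=\Ext^1(F,F)=\Rep(\overline Q,\n)$ has a constant symplectic form $\Omega$, and an action of a maximal compact subgroup $K$ of $\Aut(F)/\CC^*$. Each $\sigma$ near $\sigma_0$ gives a parameter $\theta(\sigma)$, hence a quiver variety $\M_{\theta(\sigma)}\to\M_0$. The following is a short form of Theorem \ref{main}.

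\begin{theorem}\label{intro}
There are a ball $U\subset V$ and a symplectic isomorphism $\psi$ from a neighbourhood $\cV$ of $0\in\M_0$ onto a neighbourhood of $[F]\in M_{\sigma_0}(v)$ with the following property. For every generic $\sigma$ close to $\sigma_0$ there is a $K$-invariant real-analytic function $\Psi_\sigma$ on $U$ such that:
\begin{enumerate}
\item[(i)] $(dd^c\Psi_\sigma,\Omega)$ is a hyperk\"ahler structure on $U$;
\item[(ii)] over $\cV$, the map $\psi$ lifts to an isomorphism of hyperk\"ahler manifolds between the quotient of this structure by $K$ at level $\theta(\sigma)$ and $(M_\sigma(v),\omega_\sigma)$.
\end{enumerate}
The functions $\Psi_\sigma$ extend holomorphically, with a common bound, to a fixed complex neighbourhood of $U$.
\end{theorem}

Let us comment on the statement. The setting includes the resolutions of \cite{AS1} and the Hilbert--Chow morphism. The singularities need not be isolated, or of quotient type. Since the $\Psi_\sigma$ form a normal family, the degeneration of $\omega_\sigma$ is caused entirely by the level $\theta(\sigma)$ tending to a critical value. One consequence is that the singular Ricci-flat metric has a convergent expansion at $[F]$, with integer exponents and no logarithms (Corollary \ref{exp}).

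The closest results on the metric side concern limits. Hein--Sun \cite{HS} and Chiu--Sz\'ekelyhidi \cite{CS} proved that singular Ricci-flat metrics approach their tangent cones at a polynomial rate, when the germ is that of the cone. Namikawa--Odaka \cite{NO} showed that this applies to projective symplectic varieties with a symplectic resolution. Tazoe \cite{Ta} studied the bubbles of polarized K3 surfaces, and Kotani \cite{Ko} proved a Torelli-type theorem for hyperk\"ahler quotients. Theorem \ref{intro} is an identity of metrics on a fixed open set. As far as we know it is new even for $v^2=0$, when $M_\sigma(v)$ is a K3 surface. An infinite-dimensional quotient for Kummer surfaces is considered in \cite{KTZ}.

The proof uses twistor spaces, as did the Kummer constructions of Topiwala \cite{Top} and LeBrun--Singer \cite{LS}. It needs no estimate of $\omega_\sigma$ near the exceptional locus. Away from that locus, known results show that a rescaling of $\omega_\sigma$ is close to Nakajima's cone metric. We deduce that its twistor space is glued from two copies of the standard deformation of $\M_0$ by Hamiltonian flows. By Hartogs' theorem the Hamiltonians extend to invariant functions on $V$. There they glue a second twistor space, which defines $\Psi_\sigma$. The Newton iterations that we use are of the kind familiar from normal form theory.

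Two limitations should be noted. The rationality of $\sigma_0$ is needed in order to quote the results on tangent cones, although $\sigma$ may be irrational. Also, we do not prove that $\Psi_\sigma$ can be chosen to depend analytically on $\sigma$.

The paper is organized as follows. {\bf Section \ref{gen}} collects facts on quiver varieties and twistor spaces. In {\bf Section \ref{hart}} we solve a Cousin problem, with estimates, on a Hartogs figure in $\M_0$. {\bf Section \ref{rig}} proves a rigidity theorem for hyperk\"ahler metrics close to the cone. The main theorem is stated in {\bf Section \ref{stat}} and proved in {\bf Section \ref{pf}}.

\section{Generalities on quiver varieties and twistor spaces}\label{gen}

Varieties carry their reduced structure, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\subsection{Quiver varieties}
Let $Q$ be a quiver and $\n=(n_i)$ a dimension vector. Put $V=\Rep(\overline Q,\n)$, $G=\prod GL(n_i)/\CC^*$ and $K=\prod U(n_i)/U(1)$. The space $V$ has a $K$-invariant Hermitian product and an antiunitary map $j$ which commutes with $K$, with $j^2=-1$ and $\Omega(x,jy)=\langle x,y\rangle$. The complex and real moment maps are
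\[
\mu(x)(a)=\tfrac12\Omega(ax,x),\qquad \mu_\RR(x)(a)=\langle ax,x\rangle,\qquad a\in\mathfrak g .
\]
We identify $\z=(\mathfrak g^*)^G$ with $\n^\perp\otimes\CC$ by $\theta(a)=\sum\theta_i\operatorname{tr}a_i$.

A real $\theta\in\z$ is \emph{generic} if $\theta\cdot\beta\ne0$ for all dimension vectors $\beta\le\n$ other than $0$ and $\n$. The generic parameters form finitely many open cones. On each cone, $Y=\M_\theta=\mu^{-1}(0)\git_\theta G$ is a fixed smooth variety \cite{Ki,Na}. We denote its symplectic form by $\Omega$ again, and the real line bundle attached to $\theta$ by $L_\theta$. The variety $C=\M_0$ is normal \cite{CB}.

\emph{In Sections \ref{gen}--\ref{rig} we fix one cone of generic parameters, and we assume that $\xi:Y\to C$ is birational and $\dim Y=2m>0$.} Then $C$ has rational Gorenstein singularities and $H^q(Y,\cO)=0$ for $q>0$.

Write $[x]$ for the image of $x$ in $V\git G$. Over each $p\in C$, the vectors with $\mu_\RR=0$ form one $K$-orbit. We call them the \emph{minimal vectors}, and write $r(p)$ for their norm. Scalar multiplication induces dilations $D_t$ of $C$ and of $Y$. We write $B_t$ for $\{r<t\}$ in either space.

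Let $C^\circ\subset C$ be the open orbit-type stratum. The strata are hyperk\"ahler \cite{DaS}, so $C\setminus C^\circ$ has codimension at least two. The map $\xi$ is an isomorphism over $C^\circ$, and $\omega_0=dd^cr^2$ is Nakajima's cone metric there.

Call a function $\Psi$ on $V$ \emph{admissible} if it is smooth, $K$-invariant, strictly plurisubharmonic, and equal to $|x|^2$ outside a compact set. Its moment map is $\mu_\Psi(x)(a)=\partial\Psi_x(ax)$.

\begin{lem}\label{KN}
Let $\Psi$ be admissible and $\theta$ real. Every $\theta$-stable orbit in $\mu^{-1}(0)$ meets $\mu_\Psi^{-1}(\theta)$ in one $K$-orbit, and no unstable orbit meets it. The form $dd^c\Psi$ descends to a K\"ahler form $\omega_{\Psi,\theta}\in c_1(L_\theta)$ on the stable locus, which depends continuously on $(\Psi,\theta)$.

Suppose that $\theta\to0$ and $\Psi\to|x|^2$ in $C^1$, with $\Psi-|x|^2$ supported in a fixed ball. Then the $K$-orbit over $p$ tends to the minimal vectors over $\xi(p)$, uniformly for $p\in B_1$.
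\end{lem}

\begin{proof}
Consider the Kempf--Ness function $g\mapsto\Psi(gx)-\sum\theta_i\log|\det g_i|^2$. It is geodesically convex on $K\backslash G$, and its critical points are given by $\mu_\Psi(gx)=\theta$. It differs from the function for $|x|^2$ by a bounded amount. Hence it is bounded below exactly when $x$ is semistable, and it is proper, with a nondegenerate minimum, when $x$ is stable \cite{Ki}. Its minimum value is a potential for $\omega_{\Psi,\theta}$ and defines a metric on $L_\theta$.

The last assertion follows by compactness from the inequality $|x|^2\le\mathrm{const}\,(r([x])^2+|\mu_\RR(x)|)$, which holds by homogeneity.
\end{proof}

For $\Psi=|x|^2$ we obtain Nakajima's metric $\omega_\theta$. If $(dd^c\Psi,\Omega)$ is hyperk\"ahler near a point of the level set, then $(\omega_{\Psi,\theta},\Omega)$ is its hyperk\"ahler quotient there.

\subsection{Twistor spaces}
Our reference is \cite{HKLR}. For a hyperk\"ahler structure $(\omega,\Omega)$ on a manifold $X$ of complex dimension $2k$, put
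\begin{equation}\label{pencil}
\Omega_\zeta=\Omega+\kappa\zeta\,\omega+\zeta^2\,\overline\Omega,\qquad \zeta'=-1/\bar\zeta .
\end{equation}
Here $\kappa\in i\RR$ is the constant for which, on $(V,dd^c|x|^2)$, the form $\Omega_\zeta$ is the pull-back of $\Omega$ by $x\mapsto x+\zeta jx$. Conversely, let $\Omega$ be holomorphic symplectic and let $\omega$ be a closed real $2$-form. The identity $\Omega_\zeta^{k+1}=0$, for all $\zeta$, says that $\omega$ has type $(1,1)$ and that the quaternionic relations hold. If in addition $\omega>0$, then $(\omega,\Omega)$ is hyperk\"ahler.

The twistor space is $X\times\PP^1$, with a complex structure for which $\Omega_\zeta$ is holomorphic symplectic on the fibre over $\zeta\in\CC$. Its real structure is $(p,\zeta)\mapsto(p,\zeta')$. The \emph{twistor lines} $\{p\}\times\PP^1$ are holomorphic, with normal bundle $\cO(1)^{2k}$.

Over $\CC$, the twistor space of $V$ is $V\times\CC$, and its lines are $\zeta\mapsto x+\zeta jx$. We have
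\begin{equation}\label{tau}
\mu(x+\zeta jx)=\mu(x)+\zeta\mu_\RR(x)+\zeta^2\mu(jx),
\end{equation}
and the real structure is $\tau(y,\zeta)=(\zeta'jy,\zeta')$. In the same way, the twistor space of $(C^\circ,\omega_0)$ is identified over $\CC$ with the product $C^\circ\times\CC$ by the symplectic biholomorphism
\[
\iota(p,\zeta)=([x+\zeta jx],\zeta),\qquad x\text{ a minimal vector over }p .
\]
This map multiplies $r$ by $(1+|\zeta|^2)^{1/2}$.

\subsection{The standard deformation}
Let $\cY=\mu^{-1}(\z)\git_\theta G$. It is a smooth family of symplectic varieties over $\z$, with central fibre $Y$. Put $\cC=\operatorname{Spec}H^0(\cY,\cO)$, and write $\lambda:\cC\to\z$ for the projection.

\begin{lem}\label{family}
The variety $\cC$ is Cohen--Macaulay and flat over $\z$, with central fibre $C$. It is a closed subvariety of $V\git G$, and $\cY\to\cC$ is an isomorphism near $C^\circ$.
\end{lem}

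\begin{proof}
The groups $H^q(\cY,\cO)$ are finitely generated graded $\CC[V]^G$-modules. Cut by one linear form on $\z$ at a time and apply the graded Nakayama lemma. Since $H^q(Y,\cO)=0$ for $q>0$, the higher groups vanish, and $H^0(\cY,\cO)$ is flat over $\CC[\z]$ with fibre $\CC[C]$. The map $\CC[V]^G\to\CC[C]$ is onto, so $\CC[V]^G\to\CC[\cC]$ is onto as well. The remaining assertions follow from those for $C$ by flatness.
\end{proof}

For generic $\theta$ put
\[
\cC^\theta=\{(y,\zeta)\in\cC\times\CC:\ \lambda(y)=\zeta\theta\}.
\]
For $\zeta\ne0$ every point of $\mu^{-1}(\zeta\theta)$ is a simple representation, so the fibre is $\mu^{-1}(\zeta\theta)/G$. It follows that $\tau$ acts on $\cC^\theta$ over $\CC^*$. We fix an embedding $V\git G\subset\CC^L$ and use it to measure distances and to subtract maps.

\section{A Hartogs figure in a quiver variety}\label{hart}

\subsection{The figure}
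Choose $f_1,\dots,f_{2m}\in\CC[V]^G$, homogeneous of one even degree $d$, with the following properties. They form a system of parameters on $C$; the functions $f_1$ and $f_2$ vanish on $C\setminus C^\circ$; and $f_k(jx)=\overline{f_k(x)}$. This is possible because $C\setminus C^\circ$ is $j$-invariant and has codimension at least two. Multiplying by large constants, we assume that $\{\max|f_k|\le2\}\subset B_1$ in $C$. By Lemma \ref{family}, $\CC[\cC]$ is free over $\CC[f,\lambda]$. Let $(e_l)$ be a homogeneous basis, lifted to $\CC[V]^G$.

Fix $R>0$ such that $|f_k(x)|<1/4$ for $|x|<8R$ and all $k$. Choose $p_0\in B_{R/2}\cap C^\circ$ whose line $\iota(p_0,\zeta)$ avoids $\{f_1=f_2=0\}$ for $|\zeta|\le2$. A general point will do, since this set has real codimension four.

For $b>0$, $i=1,2$ and small $s\in\RR$, consider in the fibre $\cC_\lambda$ the domains
\begin{equation}\label{dom}
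A_i^s=\{\,|f_k|<1-s\ \text{for all }k,\ \ |f_i|>b+s\,\},\qquad A_{12}^s=A_1^s\cap A_2^s,\qquad A^s=A_1^s\cup A_2^s .
\end{equation}

\begin{lem}\label{top}
After multiplying the $f_k$ by general real constants close to $1$, one can choose $b$ and $s_0>0$ so that the following holds for small $\lambda$ and $|s|\le4s_0$.
\begin{enumerate}
\item[(i)] The closures of $A_1^s$, $A_2^s$ and $A_{12}^s$ form smooth families of compact connected manifolds with corners, in the smooth locus of $\cC\to\z$.
\item[(ii)] $H^1(A^s,\CC)=0$.
\item[(iii)] For $\lambda=0$ the domain $A^s$ contains the line of $p_0$ over $|\zeta|\le2$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $\lambda=0$ and $s=0$. By Sard's theorem and semialgebraicity, the boundary faces are transversal for general constants and all small $b$. By Hardt's semialgebraic triviality theorem, for small $b$ each domain has the homotopy type of the domain with $b=0$.

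For $b=0$ the domains are complements of proper analytic subsets in a connected normal space, so they are connected. Moreover $A^0$ is then homotopy equivalent to $C\setminus\{f_1=f_2=0\}$. This has the fundamental group of $C_{\rm reg}$, which is finite \cite{Br}. Property (iii) holds for small $b$. By transversality, all these properties persist for small $(\lambda,s)$.
\end{proof}

For $*\in\{1,2,12\}$, let $W_*\subset\cC$ be the union of the domains $A_*^{-4s_0}$ over a small ball in $\z$. It is a Stein manifold. By the Docquier--Grauert theorem there are holomorphic retractions $\rho_\lambda$ of neighbourhoods in $\CC^L$ onto its fibres, which depend holomorphically on $\lambda$. They also trivialize $W_*\to\z$ holomorphically near any compact subset of the central fibre.

From now on $\theta$ is small, and $A_*^s$ and $A^s$ denote subsets of the total space $\cC^\theta$. They are defined by \eqref{dom}, with $F_k$ in place of $f_k$, in one of two cases.
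\begin{itemize}
\item \emph{The disc}: $|\zeta|<3-s$ and $F_k=f_k$.
\item \emph{The annulus}: $\zeta\in\Lambda$ and $F_k=\zeta^{-d/2}f_k$.
\end{itemize}
Here $\Lambda$ is a thin annulus around the unit circle, invariant under $\zeta\mapsto\zeta'$. We take it so thin that passing from $f_k$ to $F_k$ changes the radii by less than $s_0/10$. In the annulus case the domains are $\tau$-invariant.

Forms, vector fields and symplectic maps are holomorphic, and relative over the $\zeta$-line. The norm $\|\cdot\|_s$ is the supremum over the relevant domain. The constants $c$, $c_0$ and $p$ are independent of $\theta$, $s$ and $\delta$, and may change from line to line. We always have $0\le s<s+\delta\le3s_0$.

\subsection{The Cousin problem}

\begin{lem}\label{fun}
A holomorphic function $H$ on $A_*^s$ has a unique expression $H=\sum h_l(F,\zeta)e_l$ with $h_l$ holomorphic, and $\|h_l\|_{s+\delta}\le c\delta^{-p}\|H\|_s$. If $H$ is defined on $A^s$, then the $h_l$ extend to the polydisc $\{\max|F_k|<1-s\}$, with the same bound.
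\end{lem}

\begin{proof}
The expression exists by freeness. Let $\Delta(f,\lambda)=\det(\operatorname{Tr}e_ke_l)$. Cramer's rule, applied to the traces of the functions $He_k$, gives $|\Delta h_l|\le c\|H\|_s$. The part of $\Delta$ of top degree $p$ in $f$ is $\Delta(f,0)$, which is nonzero because $C$ is reduced.

Fix a direction on which this part does not vanish. Every disc of radius $\delta$ in that direction contains a concentric circle on which $|\Delta|\ge\delta^p/c$. The maximum principle gives the bound. The last assertion is Hartogs' theorem in the variables $F_1,F_2$.
\end{proof}

Call a closed $1$-form on $A_{12}^s$ a \emph{coboundary} if it is the difference of closed $1$-forms on $A_1^s$ and $A_2^s$. In the disc case this also makes sense modulo a power of $\zeta$.

\begin{lem}\label{split}
Every bounded closed $1$-form $\alpha$ on $A_{12}^s$ can be written as $\alpha=\alpha_1-\alpha_2+\alpha_0$. Here $\alpha_1,\alpha_2,\alpha_0$ are closed forms on $A_1^{s+\delta},A_2^{s+\delta},A_{12}^{s+\delta}$ respectively, with norms at most $c\delta^{-p}\|\alpha\|_s$. The decomposition is linear over functions of $\zeta$. Moreover:
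\begin{enumerate}
\item[(i)] if $\alpha$ is a coboundary, then $\alpha_0=0$;
\item[(ii)] if $\alpha$ is a coboundary modulo $\zeta^M$, then $\alpha_0\equiv0$ modulo $\zeta^M$ and $\|\alpha_0\|_{s+\delta}\le c\delta^{-p}e^{-c_0M\delta}\|\alpha\|_s$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{top} and Mayer--Vietoris, the difference map $H^1(A_1)\oplus H^1(A_2)\to H^1(A_{12})$ is injective on each fibre. Fix a complement to its image. Represent bases of the two summands and of the complement by closed holomorphic forms on the Stein manifolds $W_1$, $W_2$ and $W_{12}$.

The periods of $\alpha$ are holomorphic in $\zeta$ and bounded by $c\|\alpha\|_s$. Subtract the corresponding combination of basis forms, and distribute it among $\alpha_1$, $\alpha_2$ and $\alpha_0$. What remains is exact on the fibres. These are connected and have bounded intrinsic diameter. Integrating from a holomorphic section, we write the remainder as $dH$ with $\|H\|_s\le c\|\alpha\|_s$.

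Expand the coefficients $h_l$ of $H$ as Laurent series in $F_1,F_2$. Let $H_1$ collect the terms in which $F_2$ has nonnegative exponent. Let $H_0$ collect those in which both exponents are negative, and let $-H_2$ collect the others. Add $dH_i$ to $\alpha_i$ for $i=0,1,2$. The bounds follow from Lemma \ref{fun} and Cauchy's estimates.

Suppose that $\alpha=\alpha_1'-\alpha_2'$ is a coboundary. Its periods have no component in the complement. By injectivity, $\alpha_1'$ and $\alpha_2'$ become exact after the subtraction of the basis forms. Hence $H$ is a difference of functions on $A_1^s$ and $A_2^s$, and $H_0=0$. The same argument works modulo $\zeta^M$. The exponential factor comes from the Schwarz lemma in $\zeta$, applied to the coefficients of $H_0$ and of the basis forms.
\end{proof}

\subsection{Symplectic maps close to the identity}
For a closed $1$-form $\nu$, let $X_\nu$ be the vector field whose contraction with $\Omega$ is $\nu$, and let $\exp X_\nu$ be its time-one flow.

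\begin{lem}\label{log}
Let $\gamma:A_*^s\to\cC^\theta$ be symplectic, with $\|\gamma-\id\|_s=\varepsilon\le\delta/c$. Then there is a closed $1$-form $\nu$ on $A_*^{s+\delta}$ with
\[
\|\gamma-\id-X_\nu\|_{s+\delta}\le c\delta^{-1}\varepsilon^2 .
\]
If $\gamma\equiv\id$ modulo $\zeta^N$, then $\gamma-\id\equiv X_\nu$ modulo $\zeta^{2N}$.
\end{lem}

\begin{proof}
Put $\gamma_u=\rho_{\zeta\theta}((1-u)\,\id+u\gamma)$ and $\nu=\int_0^1\Omega(\partial_u\gamma_u,d\gamma_u)\,du$. Then $d\nu=\gamma^*\Omega-\Omega=0$. The other two assertions follow from Taylor's formula and Cauchy's estimates.
\end{proof}

For the same reasons, flows and compositions of maps of size $\varepsilon$ are additive up to an error $c\delta^{-1}\varepsilon^2$. If the maps are the identity modulo $\zeta^N$, the error vanishes modulo $\zeta^{2N}$.

Finally, put $\delta_k=s_0/(2(k+1)^2)$, so that $\sum_{k\ge0}\delta_k<s_0$. We shall meet the recursion
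\begin{equation}\label{rec}
\varepsilon_{k+1}\le c\,\delta_k^{-p}\bigl(\varepsilon_k^2+e^{-c_02^k\delta_k}\varepsilon_k\bigr).
\end{equation}
For small $\varepsilon_0$ it implies $\varepsilon_k\le c'2^{-k}\varepsilon_0$. Indeed, the coefficient of the linear term is at most $1/4$ from some index $k_0$ on, and $\varepsilon_{k_0}=O(\varepsilon_0)$. Since $\delta_k^{-p}$ grows only polynomially, induction then gives $c\delta_k^{-p}\varepsilon_k\le1/4$ and $\varepsilon_{k+1}\le\varepsilon_k/2$ for $k\ge k_0$.

\section{Hyperk\"ahler metrics close to the cone}\label{rig}

Let $U=\{|x|<R\}\subset V$. The central result of the paper is the following.

\begin{theorem}\label{rigid}
There is a complex neighbourhood $U^\CC\subset V\times\overline V$ of $\overline U$ with the following property. Let $\epsilon>0$. Let $\theta$ be generic and sufficiently small, and let $\omega$ be a K\"ahler form on $B_1\subset Y$ such that
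\begin{enumerate}
\item[(a)] $(\omega,\Omega)$ is hyperk\"ahler and $[\omega]=c_1(L_\theta)$;
\item[(b)] $\omega$ is sufficiently close to $\omega_0$ in $C^\infty_{\rm loc}(B_1\cap C^\circ)$.
\end{enumerate}
Then there is an admissible $\Psi$ such that $(dd^c\Psi,\Omega)$ is hyperk\"ahler on $U$, the level set over $B_{R/2}$ lies in $U$, and
\[
\omega=\omega_{\Psi,\theta}\quad\text{on }B_{R/2}\subset Y .
\]
The function $\Psi-|x|^2$ vanishes at $0$ with its differential. It extends holomorphically from $U$ to $U^\CC$, where it is bounded by $\epsilon$.
\end{theorem}

It suffices to treat a sequence with $\theta\to0$ and $\omega\to\omega_0$. The symbol $o(1)$ refers to this sequence. Let $Z$ be the twistor space of $(B_1,\omega,\Omega)$. Over $B_1\cap C^\circ$ it has the same underlying manifold as the twistor space of the cone. A map $\varphi$ from a part of $\cC^\theta$ to $Z$ is \emph{near the identity} if $\iota\circ\varphi-\id=o(1)$.

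\subsection{First step: a chart over the disc}

\begin{lem}\label{formal}
Over $\CC[[\zeta]]$, the family $Z$ and the pull-back of $\cY$ by $\zeta\mapsto\zeta\theta$ are isomorphic as symplectic deformations of $B_1$.
\end{lem}

\begin{proof}
This is the period argument of Kaledin and Verbitsky \cite{KV}. By \eqref{tau}, the second family is the twistor family of $\omega_\theta$. By \eqref{pencil} and (a), the two families have the same periods in $H^2(B_1,\CC)[[\zeta]]$.

The obstruction to extending an isomorphism modulo $\zeta^N$ to the next order lies in $H^1(B_1,\Omega^1_{\rm cl})$. Its image in $H^2(B_1,\CC)$ is the difference of the coefficients of $\zeta^N$ in the periods. The kernel of $H^1(\Omega^1_{\rm cl})\to H^2(\CC)$ is a quotient of $H^1(B_1,\cO)$. This group vanishes, because $B_1$ resolves a Stein space with rational singularities.
\end{proof}

\begin{lem}\label{pieces}
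In the disc case there are symplectic embeddings $\varphi_i:A_i^{-s_0}\to Z$, $i=1,2$, which are near the identity and equal to the identity over $\zeta=0$.
\end{lem}

\begin{proof}
Let $W\subset C^\circ$ be the central fibre of $W_i$. Take a large relatively compact strongly pseudoconvex domain in $W\times\{|\zeta|<4\}$, and transport it by $\iota^{-1}$. By (b) it is strongly pseudoconvex in $Z$ too, with the same strictly plurisubharmonic defining function.

Let $z$ be the $\CC^L$-component of $\iota$. It is holomorphic for the twistor structure of the cone. The $(0,1)$-vectors of $Z$ are spanned by $\partial_{\bar\zeta}$ and the vectors $\bar w+\zeta J\bar w$, where $\bar w\in T^{0,1}Y$ and the tensor $J$ is determined by $(\omega,\Omega)$. Hence $\bar\partial_Zz=\zeta\eta$, where $\eta$ is smooth, $\bar\partial_Z$-closed and $o(1)$. H\"ormander's estimate and interior regularity give $u$ with $\bar\partial_Zu=\eta$ and $u=o(1)$ in $C^\infty_{\rm loc}$.

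The map $(\rho_{\zeta\theta}(z-\zeta u),\zeta)$ takes values in $\cC^\theta$. It is holomorphic, $C^1$-close to $\iota$ on compact sets, and the identity over $\zeta=0$. Let $\varphi'$ be its inverse.

It remains to correct the symplectic form. Use the retractions to trivialize the family. Then $\varphi'^*\Omega_\zeta-\Omega$ is a holomorphic function of $\zeta$ with values in the closed $2$-forms on a fixed Stein domain. It is $o(1)$ and vanishes at $\zeta=0$. Its Taylor coefficients are exact by Lemma \ref{formal}, because a formal automorphism which is the identity modulo $\zeta$ acts trivially on cohomology.

By the holomorphic de Rham theorem and the open mapping theorem, these coefficients have holomorphic primitives with proportional bounds on a slightly smaller domain. Summing them gives a primitive which is $o(1)$ and vanishes at $\zeta=0$. Moser's argument now turns $\varphi'$ into the required map.
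\end{proof}

The union $A^s$ is not Stein, and the obstructions to gluing $\varphi_1$ and $\varphi_2$ form an infinite-dimensional space. They vanish formally by Lemma \ref{formal}, and we show that this is enough.

\begin{prop}\label{chart}
In the disc case there is a symplectic map $\varphi:A^{s_0}\to Z$ which is near the identity and equal to the identity over $\zeta=0$.
\end{prop}

\begin{proof}
Suppose that we have $\varphi_1,\varphi_2$ such that $\gamma=\varphi_2^{-1}\varphi_1$ is defined on $A_{12}^s$, with $\|\gamma-\id\|_s=\varepsilon$ and $\gamma\equiv\id$ modulo $\zeta^N$. Lemma \ref{pieces} gives this with $s=0$, $N=1$ and $\varepsilon=o(1)$. Let $\nu$ be the form of Lemma \ref{log}.

We claim that $\nu$ is a coboundary modulo $\zeta^{2N}$. Let $\Phi$ be the formal isomorphism of Lemma \ref{formal}, with values in $Z$. The formal automorphisms $\Phi^{-1}\varphi_i$ agree modulo $\zeta^N$ on the overlap. So they define a symplectic automorphism of $A^s$ modulo $\zeta^N$, equal to the identity modulo $\zeta$. Its logarithm is Hamiltonian by Lemma \ref{top}(ii). The Hamiltonian lifts to all orders in $\zeta$, as one sees by writing it in the basis $(e_l)$.

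Compose $\Phi$ with the flow of such a lift. We then have $\Phi^{-1}\varphi_i=\exp X_{\nu_i}$, where $\nu_i$ is a closed formal $1$-form on $A_i^s$ divisible by $\zeta^N$. Thus $\nu\equiv\nu_1-\nu_2$ modulo $\zeta^{2N}$, as claimed.

Write $\nu=\alpha_1-\alpha_2+\alpha_0$ as in Lemma \ref{split}. The forms $\alpha_1$ and $\alpha_2$ are divisible by $\zeta^N$. Replace $\varphi_i$ by $\varphi_i\circ\exp(-X_{\alpha_i})$. The new transition map is
\[
\exp(X_{\alpha_2})\circ\gamma\circ\exp(-X_{\alpha_1})=\id+X_{\alpha_0}+O(\delta^{-p}\varepsilon^2)
\]
on $A_{12}^{s+\delta}$, and it is the identity modulo $\zeta^{2N}$. Here we have divided the loss $\delta$ among finitely many operations. They are all defined when $\delta^{-p}\varepsilon$ is small.

Iterate with $N=2^k$ and $\delta=\delta_k$. By Lemma \ref{split}(ii) the errors satisfy \eqref{rec}. The corrections are therefore summable, with sum $o(1)$. The two limit maps agree on $A_{12}^{s_0}$.
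\end{proof}

\subsection{Second step: the real structure}
Through $\varphi$, the real structure of $Z$ becomes an antiholomorphic involution $\tau_Z$, defined on the domain $A^{2s_0}$ of the annulus case. We have $\tau_Z-\tau=o(1)$. Both involutions transform the symplectic form by the same rule, so $\tau\tau_Z$ is symplectic.

\begin{prop}\label{real}
There is a holomorphic family, over $\Lambda$, of $K$-equivariant symplectic maps $P:\{|x|<7R\}\to V$, with $P-\id=o(1)$ and $\mu\circ P=\mu$. It induces a map, again written $P$, on $A^{3s_0}$, and there $\tau_Z=P^{-1}\tau P$.
\end{prop}

\begin{proof}
Let $\tau_k$ be a conjugate of $\tau_Z$ by a symplectic map. Suppose that $T=\tau\tau_k$ satisfies $\|T-\id\|_s=\varepsilon$ on $A^s$. Lemma \ref{log} gives closed forms $\nu_1,\nu_2$ on the two pieces. Their difference is a coboundary of size $O(\delta^{-1}\varepsilon^2)$. By Lemma \ref{split}(i), we can change them by $O(\delta^{-p}\varepsilon^2)$ so that they glue. By Lemma \ref{top}, the resulting form is $dH$ for a function $H$ on $A^{s+\delta}$. With $X=X_{dH}$ we have
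\[
\|H\|_{s+\delta}=O(\delta^{-p}\varepsilon),\qquad T=\id+X+O(\delta^{-p}\varepsilon^2).
\]
Since $\tau T\tau=T^{-1}$, we also have $\tau_*X=-X+O(\delta^{-p}\varepsilon^2)$. Put $P_k=\exp(X/2)$ and $\tau_{k+1}=P_k\tau_kP_k^{-1}$. Then
\[
\tau\tau_{k+1}=(\tau P_k\tau)\,T\,P_k^{-1}=\id+O(\delta^{-p}\varepsilon^2).
\]
Start with $\tau_0=\tau_Z$ and $s=2s_0$, and iterate with $\delta=\delta_k$. By \eqref{rec}, the compositions $P_k\cdots P_0$ converge on $A^{3s_0}$ to a map which conjugates $\tau_Z$ to $\tau$.

By Lemma \ref{fun}, each $H$ is the restriction of the invariant function
\[
\widetilde H(x,\zeta)=\sum h_l(F(x,\zeta),\zeta)\,e_l(x).
\]
This is defined on $\{|x|<8R\}\times\Lambda$ and has size $O(\delta^{-p}\varepsilon)$ there. The Hamiltonian flow of $\widetilde H/2$ on $V$ commutes with $K$, preserves $\mu$, and induces $P_k$ on the quotient. The bounds are summable, so the compositions of these flows converge on $\{|x|<7R\}$.
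\end{proof}

\subsection{Third step: the metric on the ball}
We now find the twistor lines for the real structure $P^{-1}\tau P$ on $V\times\Lambda$.

Let $E$ be the Sobolev space $H^1$ of $V$-valued functions on the unit circle. Let $E_+\subset E$ consist of the functions which extend holomorphically to the disc. The involution $\tau$ acts real-linearly on $E$, and exchanges the Fourier modes $k$ and $1-k$. Let $E^-$ be its $(-1)$-eigenspace. Consider the real-analytic map
\[
y\longmapsto\bigl(y(0),\ Py-\tau Py\bigr)\in V\times E^-,\qquad y\in E_+ .
\]
For $P=\id$ it is a linear isomorphism, and the preimage of $(x,0)$ is $x+\zeta jx$. Apply the contraction principle to the complexified map. For $|x|<2R$ we obtain a unique nearby $y_x\in E_+$ such that $y_x(0)=x$ and $Py_x$ is $\tau$-invariant. It is $K$-equivariant in $x$. The difference $y_x-(x+\zeta jx)$ is holomorphic and $o(1)$ for $x$ in a fixed complex neighbourhood of the ball.

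Let $\widetilde\Omega_\zeta$ be the pull-back of $\Omega$ by $x\mapsto y_x(\zeta)$. It is closed, holomorphic in $|\zeta|<1$, and equal to $\Omega$ at $\zeta=0$. Since $P$ is symplectic, $\widetilde\Omega_{\zeta'}=\zeta'^2\,\overline{\widetilde\Omega_\zeta}$ on the unit circle. Comparing Fourier coefficients gives
\begin{equation}\label{amb}
\widetilde\Omega_\zeta=\Omega+\kappa\zeta\,\widetilde\omega+\zeta^2\,\overline\Omega,
\end{equation}
where $\widetilde\omega$ is real, closed, $K$-invariant and close to the flat form. As a pull-back of $\Omega$, the form $\widetilde\Omega_\zeta$ has rank at most $\dim_\CC V$. Thus $(\widetilde\omega,\Omega)$ is hyperk\"ahler, by the criterion after \eqref{pencil}.

Let $\Psi$ be the potential of $\widetilde\omega$ whose Taylor series at $0$ has no pluriharmonic terms. It is $K$-invariant, and $\Psi-|x|^2=o(1)$ on a fixed complex neighbourhood. We make it admissible by cutting off $\Psi-|x|^2$ between the radii $3R/2$ and $2R$.

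Since $P$ preserves $\mu$, the same Fourier argument gives
\begin{equation}\label{mom}
\mu(y_x(\zeta))=\mu(x)+\zeta\,\widetilde\mu(x)+\zeta^2\mu(jx).
\end{equation}
By equivariance, the left side is a moment map for $\widetilde\Omega_\zeta$. So $\widetilde\mu$ is a moment map for $\widetilde\omega$. It vanishes at $0$, because $y_0$ takes values in $V^K$. Hence $\widetilde\mu=\mu_\Psi$ on $U$.

\subsection{Last step: comparison of the metrics}
By Lemma \ref{KN}, the level set over $B_{R/2}$ eventually lies in $U$. Let $p$ vary in a small neighbourhood of $p_0$, and let $x$ be a point of the level set over $p$. By \eqref{mom} we have $\mu(y_x(\zeta))=\zeta\theta$. So $[y_x]$ is a section of $\cC^\theta$ over the closed unit disc.

This section is uniformly close to $\iota(p,\cdot)$. By Lemma \ref{top}(iii) it lies in the domains of Propositions \ref{chart} and \ref{real}. It is $\tau_Z$-invariant on the unit circle. By reflection, $\varphi([y_x])$ extends to a real holomorphic section $\zeta\mapsto(q(\zeta),\zeta)$ of $Z\to\PP^1$, with
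\[
q(0)=q(\infty)=p,\qquad q-p=o(1).
\]

We claim that eventually $q\equiv p$, for all such $p$. Otherwise, choose nonconstant maps $q$ along a subsequence, with $p$ converging. In real coordinates near $p_0$, the function $w=(q-p)/\sup|q-p|$ satisfies a linear Cauchy--Riemann system. Its coefficients converge uniformly to those of the normal bundle of a twistor line of the cone. By elliptic estimates, a subsequence of the $w$ converges uniformly to a nonzero holomorphic section of $\cO(1)^{2m}$. This section vanishes at $0$ and $\infty$, which is impossible.

Therefore $\varphi([y_x(\zeta)],\zeta)=(p,\zeta)$. Since $\varphi$ is symplectic, the restriction of $\widetilde\Omega_\zeta$ to the level set is the pull-back of $\Omega+\kappa\zeta\omega+\zeta^2\overline\Omega$. The coefficient of $\zeta$ in \eqref{amb} shows that $\omega_{\Psi,\theta}=\omega$ near $p_0$.

Both forms are real-analytic on the connected manifold $B_{R/2}\subset Y$, since they are Ricci-flat K\"ahler forms. Hence they agree on all of it. This proves Theorem \ref{rigid}. \qed

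\section{Statement of the main theorem}\label{stat}

Let $S$ and $v$ be as in the Introduction. Let $\sigma$ lie in Bridgeland's component $\operatorname{Stab}^\dagger(S)$, with central charge $Z_\sigma$. Define $w_\sigma\in v^\perp\otimes\RR$ by requiring that $w_\sigma^2=1$ and that $(w_\sigma,\cdot)$ be a positive multiple of $\operatorname{Im}(-Z_\sigma(\cdot)/Z_\sigma(v))$.

We say that $\sigma$ is \emph{generic} if it lies on no wall for $v$, and \emph{rational} if $w_\sigma$ is proportional to a rational vector. For generic $\sigma$, the space $M_\sigma(v)$ is a projective irreducible symplectic manifold, and the determinant class $\ell_\sigma$ attached to $w_\sigma$ is ample \cite{BM}. Let $\omega_\sigma\in\ell_\sigma$ be the Ricci-flat form.

Fix a rational $\sigma_0$. \emph{We assume that the morphisms $h:M_\sigma(v)\to M_{\sigma_0}(v)$ from the adjacent chambers are birational.} This holds if $\sigma_0$ lies on no totally semistable wall \cite{AS2}, and it also holds for the Hilbert--Chow morphism. Let $\omega_{\sigma_0}$ be the singular Ricci-flat metric in $\ell_{\sigma_0}$ \cite{EGZ}. The classes $\ell_\sigma$ all have the same volume. We can therefore normalize the symplectic form $\Omega_M$ once, so that every pair $(\omega_\sigma,\Omega_M)$ is hyperk\"ahler.

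Let $F=\bigoplus F_i^{\oplus n_i}$ be a $\sigma_0$-polystable object of class $v$, with distinct stable summands $F_i$. Let $Q$ be its Ext-quiver, and put
\[
\theta(\sigma)_i=(w_\sigma,v(F_i)).
\]
For pure sheaves of dimension one, and polarizations with $H\cdot c_1(F)=H_0\cdot c_1(F)$, this is proportional to the character $c_1(F_i)\cdot(H-H_0)$ of \cite{AS1}. We start from the following known result.

\begin{theorem}[\cite{AS1,AS2}; see also \cite{To,HL,Da}]\label{known}
There is an isomorphism of analytic germs $\psi:(\M_0,0)\to(M_{\sigma_0}(v),[F])$ with the following property. For generic $\sigma$ close to $\sigma_0$, it lifts to an isomorphism between the parts of $\M_{\theta(\sigma)}$ and $M_\sigma(v)$ over these germs, and $\psi^*\ell_\sigma=c_1(L_{\theta(\sigma)})$.
\end{theorem}

The last equality holds because $\psi$ comes from an isomorphism of stacks, and $\Aut(F)$ acts on the fibre of the determinant bundle at $F$ through $\theta(\sigma)$.

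\begin{theorem}\label{main}
The isomorphism $\psi$ of Theorem \ref{known} can be chosen so that $\psi^*\Omega_M=\Omega$ and the following holds. There are a ball $U\subset\Ext^1(F,F)$, a neighbourhood $\cV$ of $0\in\M_0$, and a neighbourhood $\mathcal N$ of $\sigma_0$, such that for every generic $\sigma\in\mathcal N$ there is an admissible function $\Psi_\sigma$ with these properties.
\begin{enumerate}
\item[(i)] The pair $(dd^c\Psi_\sigma,\Omega)$ is hyperk\"ahler on $U$. The part of the level set $\mu^{-1}(0)\cap\mu_{\Psi_\sigma}^{-1}(\theta(\sigma))$ over $\cV$ lies in $U$.
\item[(ii)] On the whole preimage of $\cV$ in $\M_{\theta(\sigma)}$,
\[
\psi^*\omega_\sigma=\omega_{\Psi_\sigma,\theta(\sigma)} .
\]
\item[(iii)] The functions $\Psi_\sigma$ vanish at $0$ with their differentials, and are uniformly strictly plurisubharmonic. They extend holomorphically, with a common bound, to a fixed complex neighbourhood of $\overline U$.
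\end{enumerate}
The same holds for $\sigma=\sigma_0$ and $\theta=0$, with {\rm(ii)} asserted on the locus of simple representations.
\end{theorem}

\begin{cor}\label{exp}
On every compact set of simple representations in $\M_0$ there is an expansion
\[
t^{-2}D_t^*\psi^*\omega_{\sigma_0}=\omega_0+t\,\omega_{(1)}+t^2\omega_{(2)}+\cdots
\]
which converges for small $t>0$.
\end{cor}

\begin{rem}\label{flat}
One can never take $\Psi_\sigma=|x|^2$ for generic $\sigma$. The circle in $\CC^*$ acts on Nakajima's metric by nontrivial isometries. A local Killing field on the simply connected real-analytic manifold $M_\sigma(v)$ would extend globally \cite{No}, and would then vanish by Bochner's theorem.
\end{rem}

\section{Proof of the main theorem}\label{pf}

By Theorem \ref{known} and homogeneity, the morphisms $\M_{\theta(\sigma)}\to C=\M_0$ are birational. So Sections \ref{gen}--\ref{rig} apply. We first normalize $\psi$.

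\begin{prop}\label{norm}
One can choose $\psi$ in Theorem \ref{known} so that $\psi^*\Omega_M=\Omega$ and
\[
t^{-2}D_t^*\psi^*\omega_{\sigma_0}\longrightarrow\omega_0\quad\text{in }C^\infty_{\rm loc}(C^\circ),\qquad\text{as }t\to0 .
\]
\end{prop}

\begin{proof}
A holomorphic vector field on $C$ lifts to every symplectic resolution: contract it with $\Omega$, and extend the resulting $1$-form \cite{GKKP}. We may therefore compose $\psi$ with flows of vector fields which fix $0$, without losing the properties in Theorem \ref{known}. In particular, we may use the identity component $\mathcal A$ of the group of graded automorphisms of $C$.

\emph{The metric.} A multiple of $\ell_{\sigma_0}$ is semiample on $M_\sigma(v)$ and contracts the same curves as $h$ \cite{BM}. So $M_{\sigma_0}(v)$ is a polarized symplectic variety with a projective symplectic resolution. It has a polarized smoothing, and $\omega_{\sigma_0}$ is a non-collapsed limit of polarized Ricci-flat metrics \cite[\S1]{NO}.

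For such limits, the order of vanishing at a point is the unique minimizer of the normalized volume, up to scale. The tangent cone is the K-polystable degeneration of the associated graded ring. Both depend only on the analytic germ \cite{DS,LX,LWX}; see the summary in \cite[\S2]{NO}. The cone $C$ carries the Ricci-flat K\"ahler cone metric $\omega_0$. Hence it is K-polystable, and its grading is the minimizer \cite{LX,LWX}. The tangent cone at $[F]$ is therefore $C$, with some Ricci-flat cone metric $\omega'$ for the same grading.

The germ is thus biholomorphic to that of its tangent cone. In this situation \cite[Theorem 1.1]{CS} gives an isomorphism of germs $\phi$ and an $\alpha>0$ such that $\phi^*\omega_{\sigma_0}-\omega'$ has a potential of size $O(t^{2+\alpha})$ on $B_t$. By Savin's theorem, as in \cite[\S3]{CS}, it follows that $t^{-2}D_t^*\phi^*\omega_{\sigma_0}\to\omega'$ smoothly on compact subsets of $C^\circ$.

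The automorphism $g=\phi^{-1}\psi$ of the germ $(C,0)$ preserves the minimizer. So $D_t^{-1}gD_t$ converges to a graded automorphism $g_0$, and the limit for $\psi$ is $g_0^*\omega'$. Two Ricci-flat K\"ahler cone metrics for the same grading differ by an element of $\mathcal A$ (\cite[Appendix]{DS}, \cite[Theorem 5.1]{BBEGZ}). After composing with this element, the limit is $\omega_0$.

\emph{The leading term of the symplectic form.} The forms $t^{-2}D_t^*\psi^*\Omega_M$ have constant norm for the rescaled metrics. So $\psi^*\Omega_M$ has only components of weight at least two. Its component $\Omega'$ of weight two forms a hyperk\"ahler pair with $\omega_0$.

Let $J$ and $J'$ be the parallel antilinear complex structures defined by $\Omega$ and $\Omega'$. The endomorphism $J'J^{-1}$ is parallel and unitary, and $J$ preserves its eigenspaces. Let $B$ be multiplication by $ia/2$ on the eigenspace with eigenvalue $e^{ia}$. Then $B$ is parallel and skew-Hermitian, and $e^BJe^{-B}=J'$.

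The vector field $B(r\partial_r)$ has covariant derivative $B$. Hence it is holomorphic and Killing, and it commutes with dilations. It extends to $C$ by normality. Its flow lies in $\mathcal A$ and acts on parallel tensors through $e^{\pm tB}$. Composing $\psi$ with this flow, we may assume that $\Omega'=\Omega$.

\emph{The higher terms.} Work near the central fibre of a resolution $Y$. The forms $\Omega_u=\Omega+u(\psi^*\Omega_M-\Omega)$, $0\le u\le1$, are symplectic there, because the function $\Omega_u^m/\Omega^m$ equals $1$ on that fibre. The homotopy formula for the dilations gives a primitive of $\psi^*\Omega_M-\Omega$ with weights at least three. Moser's vector field therefore has weights at least one. Its flow $g$ fixes the vertex of $C$ and satisfies $D_t^{-1}gD_t\to\id$. Replacing $\psi$ by $\psi g$ makes $\psi$ symplectic, and does not change the limit of the metrics.
\end{proof}

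\begin{proof}[Proof of Theorem \ref{main}]
Choose $\psi$ as in Proposition \ref{norm}. Let $\beta\le\n$ be different from $0$ and $\n$. The central charge at $\sigma_0$ of $\sum\beta_iv(F_i)$ is a multiple of $Z_{\sigma_0}(v)$ by a number strictly between $0$ and $1$. Since $v$ is primitive, this class is not proportional to $v$. Hence $\theta(\sigma)$ is generic for a dense set of $\sigma$. We first treat these $\sigma$. Only finitely many cones of generic parameters occur.

For small $t$, consider on $B_1$ the form
\[
\omega=t^{-2}D_t^*\psi^*\omega_\sigma .
\]
The pair $(\omega,\Omega)$ is hyperk\"ahler, and its class is that of $\theta=t^{-2}\theta(\sigma)$. As $\sigma\to\sigma_0$ we have $\theta(\sigma)\to0$. Also $\omega_\sigma\to\omega_{\sigma_0}$ smoothly on compact sets away from the exceptional locus \cite{CT}.

Choose $t$ small by Proposition \ref{norm}, and then choose $\mathcal N$ small. The hypotheses of Theorem \ref{rigid}, for a fixed small $\epsilon$, then hold for all these $\sigma\in\mathcal N$. Let $\Psi$ be the resulting function, and put
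\[
\Psi_\sigma(x)=t^2\Psi(x/t),\qquad U=\{|x|<tR\},\qquad \cV=B_{tR/3}.
\]
Properties (i)--(iii) follow.

Every other generic $\sigma\in\mathcal N$, and $\sigma_0$ itself, is a limit of those already treated. By the uniform bounds, a subsequence of the corresponding potentials converges to an admissible function satisfying (i) and (iii). Equality (ii) passes to the limit on the stable locus, by Lemma \ref{KN} and the convergence of the Ricci-flat metrics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exp}]
The left side is the reduction at level zero of $t^{-2}\Psi_{\sigma_0}(tx)$. By (iii), this function is real-analytic in $(t,x)$ up to $t=0$, where its Levi form is positive definite. On the orbit of a simple representation the minimum of the Kempf--Ness function is nondegenerate. By the analytic implicit function theorem, the reduced form is real-analytic in $t$. Its value at $t=0$ is $\omega_0$ by Proposition \ref{norm}.
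\end{proof}

\end{document}
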